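\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{obs}[thm]{Observation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Perf}{\mathrm{Perf}}
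\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Ext}{\mathrm{Ext}}
\DeclareMathOperator*{\colim}{colim}

\title{The L-Theory of the Chromatic Tower at Odd Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an odd prime $p$. We compute the $\LL$-theory of every stage and every layer of the chromatic and telescopic towers of the $p$-local sphere. The Witt groups of finite spectra of type at least $n$ consist of a single copy of $W(\bF_p)$, in degree $n$ modulo $4$. It follows that $\LL(L_n^f\bS)\simeq \LL(L_n\bS)$ at all heights, although the telescope conjecture is false, and that the $\LL$-theoretic form of Waldhausen's chromatic convergence conjecture holds for both towers. The main tool is a detection theorem: base change to complex cobordism is injective on the Witt groups of $p$-local ring spectra with involution.
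\end{abstract}

\tableofcontents

\section{Introduction}

The failure of a rational quadratic form to be unimodular at $p$ is measured by a linking form. This is the content of the classical exact sequence of Witt groups
\[0\longrightarrow W(\bZ_{(p)})\longrightarrow W(\bQ)\longrightarrow W(\bF_p)\longrightarrow 0.\]
Over the sphere spectrum, the passage from $p$-local to $p$-torsion objects is only the first step of an infinite filtration. Writing $\Sp_{\ge n}$ for the finite $p$-local spectra of type at least $n$, we have
\[\Sp_{\ge0}\supset \Sp_{\ge1}\supset\Sp_{\ge2}\supset\cdots.\]
Killing $\Sp_{\ge n+1}$ produces the telescopic sphere $L_n^f\bS$, which maps to the $E(n)$-local sphere $L_n\bS$. This map is not an equivalence for $n\ge2$ \cite{BHLS}. Waldhausen \cite{Wal84} posed the problem of understanding the algebraic $K$-theory of these rings and of the layers between them, and conjectured that the resulting tower converges to $K(\bS_{(p)})$.

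All of these categories carry Spanier--Whitehead duality, so the same problem arises for $\LL$-theory. It then asks for the classification of self-dual spectra of type $n$ up to algebraic cobordism, that is, for the higher chromatic analogues of linking forms. For the sphere itself one can perform surgery below the middle dimension, and for odd $p$ this gives $\LL(\bS_{(p)})\simeq\LL(\bZ_{(p)})$. That method needs connectivity, which is lost at every positive height. In this paper we solve the problem at all heights and all odd primes.

\subsection{Main results}

Throughout, $p$ is odd. We write $W^i=\LL_{-i}$ for the Witt groups of a stable $\infty$-category with duality; they are $4$-periodic in $i$. Recall that $W^i(\bZ_{(p)})$ and $W^i(\bF_p)$ vanish unless $4\mid i$, and that $W(\bF_p)$ is $\bZ/4$ or $(\bZ/2)^2$ according as $p\equiv3$ or $p\equiv 1$ modulo $4$.

\begin{thmA}\label{A}
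For every $n\ge1$ we have
\[W^i(\Sp_{\ge n})\cong\begin{cases}W(\bF_p)& i\equiv n \pmod 4,\\ 0&\text{otherwise.}\end{cases}\]
As a $W(\bF_p)$-module the nonzero group is generated by a self-dual spectrum with cyclic $BP$-homology.
\end{thmA}

Let $\Sp^\omega_{T(n)}$ and $\Sp^\omega_{K(n)}$ denote the compact $T(n)$-local and $K(n)$-local spectra.

\begin{thmA}\label{B}
For every $n\ge1$ the natural maps
\[\LL(\Sp^\omega_{T(n)})\longrightarrow\LL(\Sp^\omega_{K(n)}),\qquad \LL(L_n^f\bS)\longrightarrow\LL(L_n\bS)\]
are equivalences, and
\[W^i(\Sp^\omega_{K(n)})\cong W^{i-n}(\bF_p)^{\oplus2},\qquad W^i(L_n\bS)\cong W^i(\bZ_{(p)})\oplus W^{i-n}(\bF_p).\]
The first summand of $W^i(L_n\bS)$ is the image of $W^i(\bS_{(p)})$, and the second maps to zero in $W^i(L_{n-1}\bS)$.
\end{thmA}

\begin{corA}[Chromatic convergence]\label{C}
The natural maps are equivalences:
\[\LL(\bS_{(p)})\simeq\lim_n\LL(L_n^f\bS)\simeq\lim_n\LL(L_n\bS).\]
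\end{corA}
\begin{proof}
By Theorem~\ref{B} both towers of homotopy groups are pro-constant with value $\LL_*(\bS_{(p)})$. Now apply the Milnor sequence.
\end{proof}

By contrast, it is not known whether $\bS_{(p)}$ is itself the limit of the $L_n^f\bS$ (see \cite{Towers}). The classical sequence above also acquires a continuation.

\begin{corA}[Chromatic Gersten--Witt resolution]\label{D}
There is an exact sequence
\[0\to W(\bZ_{(p)})\to W(\bQ)\to W^1(\Sp^\omega_{K(1)})\to W^2(\Sp^\omega_{K(2)})\to W^3(\Sp^\omega_{K(3)})\to\cdots.\]
\end{corA}

These computations use no information about telescopic homotopy groups. What replaces it is the following counterpart of the nilpotence theorem. We give $MU$ the involution induced by complex conjugation.

\begin{thmA}\label{E}
Let $\Lambda$ be a $p$-local ring spectrum with involution, and let $\cC\subseteq\Perf(\Lambda)$ be a full stable subcategory closed under the duality. Let $\cC_{MU}\subseteq\Perf(\Lambda\otimes MU)$ be the smallest full stable subcategory containing $Y\otimes MU$ for all $Y\in\cC$. Then $W^i(\cC)\to W^i(\cC_{MU})$ is injective for all $i$.
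\end{thmA}

Our proof uses that $p$ is odd both to invert $2$ and to know that $p^s-1$ is even. We have no results at the remaining prime.

\begin{ques}
Does Theorem~\ref{E} hold for quadratic $\LL$-theory at $p=2$?
\end{ques}

\begin{rem}[Earlier work]
The $\LL$-theory of the sphere was studied by Weiss--Williams \cite{WW}, and the general framework we use is that of \cite{CDH1,CDH2,CDH3}. Land \cite{Land} and Levin \cite{Levin} determined chromatic localizations of many $\LL$-spectra. At $p=2$, Levin shows that $R\to L_n^fR$ induces an equivalence on $T(n)$-localized quadratic $\LL$-theory. These results do not see the groups of Theorem~\ref{A}, which are finite $2$-groups attached to an odd prime. At primes large compared with the height, Barkan's tensor-triangulated equivalence \cite{Bar} translates the $E(n)$-local problem into algebra. It does not cover small primes or the telescopic categories. We know of no earlier computation of $\LL(L_n\bS)$ for $n\ge1$, or of $\LL(\Sp_{\ge n})$ for $n\ge2$. On the side of $K$-theory, see Levy \cite{Levy} for height one, and \cite{BMY,Towers} for Waldhausen's conjecture. We make no claim about that conjecture.
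\end{rem}

\begin{rem}[Sources of the method]
We reach $MU$ through Ravenel's spectra $X(m)$, as Devinatz--Hopkins--Smith do \cite{DHS}, and use a form of James periodicity at each step. The comparison of a periodic ring with its homotopy ring follows the pattern of Blumberg--Mandell \cite{BM}, carried out in the filtered deformation of \cite{Pst,Bar}. The transfer in \S\ref{sec:transfer} is Scharlau's proof of injectivity for field extensions of odd degree \cite{Sch}.
\end{rem}

\section{A detection theorem for Witt groups}

\subsection{Overview and definitions}

In this section we prove Theorem~\ref{E}. The ring $X(m+1)$ is a twisted polynomial ring in one variable over $X(m)$. For an untwisted polynomial ring, injectivity on Witt groups is proved by evaluating at a point. The twisted affine line has no points, but its compactification has a point at infinity, and we evaluate there. James periodicity will show that forms supported at infinity evaluate to zero.

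\subsubsection{Witt groups}

All categories are $p$-local stable $\infty$-categories. A \emph{subcategory} of a category with duality is always full, stable and closed under the duality. It need not be closed under retracts.

A \emph{Poincar\'e object of degree $i$} is an object $X$ with a symmetric form whose adjoint $X\to\Sigma^iDX$ is an equivalence, and $W^i$ is the group of these modulo the ones admitting a lagrangian \cite{CDH1}. Since $2$ is invertible, homotopy fixed points for $C_2$ commute with homotopy groups. Hence symmetric and quadratic $\LL$-theory agree, a form is determined up to homotopy by a symmetric map in the homotopy category, and $W^i$ is Balmer's Witt group \cite{Bal}. We put $W^*=\bigoplus_{i\in\bZ/4}W^i$. It is a module over $W(\bZ_{(p)})$, with rank one forms acting by scaling.

Witt groups commute with filtered colimits, and are unchanged by surgery on an isotropic map $U\to X$. We also use the following results.
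\begin{itemize}
\item[(W1)] For a thick subcategory $\cC_0\subseteq\cC$ there is a long exact sequence
\[\cdots\to W^i(\cC_0)\to W^i(\cC)\to W^i(\cC/\cC_0)\xrightarrow{\partial}W^{i+1}(\cC_0)\to\cdots.\]
If a symmetric map in $\cC$ becomes invertible in $\cC/\cC_0$, then $\partial$ sends its class to that of its cone \cite{Bal,CDH2}.
\item[(W2)] If $\cC'\subseteq\cC$ is dense and $K_0(\cC)/K_0(\cC')$ is $p$-power torsion, then $W^*(\cC')\cong W^*(\cC)$. Indeed, the relative groups are the $C_2$-Tate cohomology groups of this quotient \cite[Appendix A]{HoS}.
\item[(W3)] If $\Lambda$ is connective and the duality on $\Perf(\Lambda)$ preserves finitely generated projectives, then $W^*(\Perf(\Lambda))\cong W^*(\Perf(\pi_0\Lambda))$ \cite[Corollary 1.2.33]{CDH3}.
\end{itemize}

\begin{obs}\label{obs:loc}
Let $\cC_0\to\cC\to\cC''$ be a sequence of idempotent complete categories with duality which is \emph{exact up to summands}: $\cC_0$ is thick in $\cC$, and $\cC/\cC_0$ is dense in $\cC''$. The cokernel of $K_0(\cC)\to K_0(\cC'')$ embeds in $K_{-1}(\cC_0)$. So if $K_{-1}(\cC_0)[1/p]=0$, then (W1) holds with $\cC''$ in place of $\cC/\cC_0$.
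\end{obs}

\begin{lem}\label{lem:simples}
Let $\cT$ be a category with duality, generated as a thick subcategory by $G_1,\dots,G_r$. Suppose that
\[[G_a,\Sigma^jG_b]=0\ \ (j<0),\qquad [G_a,G_b]=0\ \ (a\ne b),\qquad [G_a,G_a]=\bF_p,\]
and that $DG_a\simeq\Sigma^{-s}G_{a^*}$ for a fixed integer $s$. Then $K_0(\cT)$ is free on the $G_a$, we have $K_{-1}(\cT)=0$, and $W^*(\cT)$ is a free $W(\bF_p)$-module of rank $\#\{a: a=a^*\}$.
\end{lem}
\begin{proof}
The extension closure of the $G_a$ is the heart of a bounded $t$-structure. It has finite length and its simple objects are the $G_a$ (see \cite{KY}). This gives $K_0$, and $K_{-1}$ vanishes for any category with a bounded $t$-structure \cite{AGH}.

The duality $\Sigma^sD$ preserves the heart. By the theorem of the heart for $\LL$-theory (\cite[\S1.3]{CDH3}, \cite{CHN}), the groups $W^{s\pm1}$ vanish, while $W^s$ and $W^{s+2}$ are the Witt groups of symmetric and of skew forms in the heart. By d\'evissage \cite{QSS} these are sums over the self-dual simple objects. Each such object contributes $W(\bF_p)$ to one of the two groups. To the other it contributes the Witt group of alternating forms over $\bF_p$, which is zero.
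\end{proof}

\subsubsection{Rings with involution}

A \emph{ring with involution} in a symmetric monoidal $\infty$-category is a homotopy fixed point for the $C_2$-action $A\mapsto A^{\mathrm{op}}$ on $\bE_1$-algebras. These are preserved by lax symmetric monoidal functors, and an $\bE_\infty$-ring with a $C_2$-action is an example. An involution on $A$ gives a duality on perfect right modules, for which a form on $M$ is a $C_2$-equivariant $A\otimes A$-linear map $M\otimes M\to A$.

Given a map $A\to B$ of rings with involution and a subcategory $\cC\subseteq\Perf(A)$, we write $\cC_B\subseteq\Perf(B)$ for the smallest subcategory containing $Y\otimes_AB$ for all $Y\in\cC$. We do not add retracts. This construction is transitive and commutes with filtered colimits in $B$.

\subsection{Specialization at infinity}

For an increasingly filtered spectrum $M$ we write $M[a,b]=M_b/M_{a-1}$, $\gr_aM=M[a,a]$ and $M(j)_k=M_{k+j}$.

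\begin{defn}
Let $B_\bullet$ be a filtered ring with involution such that $B_k=0$ for $k<0$. Put $A=B_0$ and $B=\colim_kB_k$. We call $B_\bullet$ a \emph{James filtration} if the following hold.
\begin{itemize}
\item[(J1)] There is an integer $d$ such that $\gr_kB\simeq\Sigma^{kd}A$ as $A$-bimodules for all $k\ge0$, and the products $\gr_aB\otimes_A\gr_bB\to\gr_{a+b}B$ are equivalences for $a,b\ge0$.
\item[(J2)] For every $r$ there are arbitrarily large \emph{even} $a$ such that $\gr_aB\to B[a,a+r]$ has a retraction as a map of $A$-bimodules.
\end{itemize}
\end{defn}

For the degree filtration on $A[x]$, the retraction in (J2) is the coefficient of $x^a$.

\begin{prop}\label{prop:infinity}
If $B_\bullet$ is a James filtration, then $W^*(\cC)\to W^*(\cC_B)$ is injective for every subcategory $\cC\subseteq\Perf(A)$.
\end{prop}
\begin{proof}
We treat forms of degree $0$. For other degrees one suspends the modules in which the forms take values.

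\emph{Step 1: the compactification.}
Let $\cR_w$ be the smallest stable subcategory of filtered $B_\bullet$-modules containing $Y\otimes_AB(j)$ for $Y\in\cC$ and $|j|\le w$, and put $\cR=\bigcup_w\cR_w$. The dual of $Y\otimes_AB(j)$ is $DY\otimes_AB(-j)$, so these are categories with duality. By (J1), $M_k\in\cC$ for all $M\in\cR$ and all $k$.

Objects of $\cR$ are compact, so
\[\map_B(\colim M,\colim M')\simeq\colim_j\map_{B_\bullet}(M,M'(j)).\]
It follows that $\colim\colon\cR\to\cC_B$ is a Verdier quotient. Its kernel consists of the objects $Z$ for which $Z\to Z(m)$ is null for some $m$.

Let $\xi\in W^0(\cC)$ map to zero in $W^0(\cC_B)$. By (W1), there are an integer $w$ and a Poincar\'e object $Z$ in this kernel such that
\begin{equation}\label{eq:Z}
\xi\otimes_AB_\bullet=[Z]\quad\text{in } W^0(\cR_w).
\end{equation}
Fix $m\ge1$ such that all the maps $Z_k\to Z_{k+m}$ are null.

\emph{Step 2: evaluation at infinity.}
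For $K\ge w$, let $D_K$ be the duality on $\cC$ defined by the bimodule with involution $\omega=\gr_{2K}B$. The evaluation pairing of $M\in\cR_w$ induces maps
\begin{equation}\label{eq:perfect}
\gr_k(DM)\longrightarrow D_K(\gr_{2K-k}M).
\end{equation}
These are equivalences for $w\le k\le 2K-w$, as one checks on the generators of $\cR_w$ using (J1). In particular $\gr_K\colon\cR_w\to(\cC,D_K)$ preserves the duality.

Its composite with $Y\mapsto Y\otimes_AB_\bullet$ has underlying functor $\Sigma^{Kd}$. It is therefore an equivalence of categories with duality $(\cC,D)\simeq(\cC,D_K)$. By \eqref{eq:Z}, it suffices to find one $K\ge w$ with $[\gr_KZ]=0$ in $W^0(\cC,D_K)$.

\emph{Step 3: thickening.}
By (J2) we can choose $K\ge w+2m$ and a retraction $\lambda\colon B[2K,2K+4m]\to\omega$. Averaging $\lambda$ with its conjugate, we may assume that it is $C_2$-equivariant.

Let $\Omega$ be the filtered bimodule which is $0$ in degrees $<2K$ and constant at $\omega$ in degrees $\ge2K$. A filtered map $Y\to\Omega$ is the same as a map $(\colim Y)/Y_{2K-1}\to\omega$. Define $Z'_k=Z_{\min(k,K+2m)}$. Since $Z'\otimes Z'$ is constant from degree $2K+4m$ on, the form on $Z$ followed by $\lambda$ gives a filtered symmetric form $Z'\otimes Z'\to\Omega$.

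The part of $Z'$ in filtration $<K-2m$ multiplies all of $Z'$ into filtration $<2K$. Hence this form descends uniquely to the filtered object $Z[K-2m,K+2m]$. Because $\lambda$ is a retraction, the induced pairings on graded pieces are those of \eqref{eq:perfect}, which are perfect. We thus obtain equivalences
\begin{equation}\label{eq:window}
Z[a,b]\simeq D_K\,Z[2K-b,2K-a],\qquad K-2m\le a\le b\le K+2m.
\end{equation}
They come from one equivalence of filtered objects, so they commute up to sign with connecting maps.

In particular $V=Z[K-m,K+m]$ is a Poincar\'e object of $(\cC,D_K)$. Surgery on the isotropic map $Z[K-m,K-1]\to V$ leaves $\gr_KZ$. Therefore $[V]=[\gr_KZ]$.

\emph{Step 4: a lagrangian.}
Put $T^-=Z[K-2m,K-m-1]$, $T^+=Z[K+m+1,K+2m]$ and $U=Z_{K+m}\in\cC$. The connecting maps into and out of $V$ factor as
\[\Sigma^{-1}T^+\xrightarrow{\ e\ }U\xrightarrow{\ \iota\ }V,\qquad V\xrightarrow{\ \pi\ }\Sigma Z_{K-m-1}\xrightarrow{\ j\ }\Sigma T^-.\]
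The three maps
\[Z_{K+m}\to Z_{K+2m},\qquad Z_{K-m-1}\to Z_{K+m},\qquad Z_{K-2m-1}\to Z_{K-m-1}\]
are null. So $e$ and $\pi$ are split epimorphisms, $\iota$ and $j$ are split monomorphisms, and $\iota$ is the fibre of $\pi$.

Let $\varphi\colon V\simeq D_KV$ be the form. By \eqref{eq:window}, the map $j\pi$ is identified up to sign with $D_K(e)D_K(\iota)\varphi$. Both $j$ and $D_K(e)$ are split monomorphisms. Hence the split epimorphisms $\pi$ and $D_K(\iota)\varphi$ have the same kernel in the homotopy category. That is,
\[U\xrightarrow{\ \iota\ }V\xrightarrow{\ D_K(\iota)\varphi\ }D_KU\]
is split exact. Thus $U$ is a lagrangian of $V$, and $[\gr_KZ]=[V]=0$.
\end{proof}

\subsection{Ravenel's filtration}

\begin{const}\label{const:X}
If $C_2$ acts on a pointed space $Y$, then the action composed with reversal of loops makes $\Omega Y$ a monoid with involution, denoted $\Omega^\sigma Y$. Let $C_2$ act on $SU(m)$ by complex conjugation, and put $G_m=\Omega^\sigma SU(m)$.

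Real Bott periodicity \cite{Ati} identifies $\colim_mG_m$ with $BU$ and its conjugation action, as an infinite loop space. The $J$-homomorphism $BU\to\Pic(\bS_{(p)})$ factors through $BO$, so it is invariant under conjugation. Taking Thom spectra gives rings with involution
\[\bS_{(p)}=X(1)\to X(2)\to\cdots,\qquad\colim_mX(m)=MU_{(p)}.\]
The involution on the colimit is the $\bE_\infty$-action by conjugation. It acts on $\pi_{2j}MU$ by $(-1)^j$.

The projection of $SU(m+1)$ onto the unit sphere of $\mathbb{C}^{m+1}$ is equivariant, with fibre $SU(m)$. This sphere is $S^\sigma\wedge S^{\mathbb{C}^m}$, where $\sigma$ is the sign representation. By James' theorem, applying $\Omega^\sigma$ to it gives the free monoid $J$ on the pointed space $S^{\mathbb{C}^m}$, with the involution which conjugates letters and reverses words. The filtration $J_\bullet$ by word length is multiplicative and compatible with this involution.

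Let $B_k$ be the Thom spectrum of $G_{m+1}\times_JJ_k$. Then $B_\bullet$ is a filtered ring with involution, with $B_0=X(m)$ and colimit $X(m+1)$.
\end{const}

\begin{prop}\label{prop:james}
The filtered ring $B_\bullet$ of Construction~\ref{const:X} is a James filtration.
\end{prop}
\begin{proof}
Neither condition involves the involution, so we forget it. Put $A=X(m)$, which is an $\bE_2$-ring, and $d=2m$.

Pointwise multiplication by loops in $SU(m)$ commutes with concatenation, and exhibits $G_{m+1}\to J$ as a principal $G_m$-bundle. The map to $\Pic(\bS_{(p)})$ respects both multiplications. Consequently $B_\bullet$ is a filtered algebra in $\Mod_A$, and $B_k=\colim_{J_k}\mathcal{L}$ for a monoidal local system $\mathcal{L}$ of free $A$-modules of rank one on $J$. This is the description of $X(m+1)$ as a relative Thom spectrum; compare \cite{Bea}.

The bimodule structures arise from the monoidal functor from $A$-modules to $A$-bimodules, so it is enough to verify (J1) and (J2) in $\Mod_A$. Condition (J1) holds because $J_k/J_{k-1}=S^{kd}$ and multiplication has degree one on top cells.

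For (J2), fix $r$ and put $Y_a=\Sigma^{-ad}B[a,a+r]$. This $A$-module has one cell in each of the dimensions $0,d,\dots,rd$. Its bottom cell splits off if and only if the attaching map
\[o_a\in O_a:=[\Sigma^{-1}(Y_a/A),A]_A\]
is zero. Filter $O_a=F^1\supseteq\dots\supseteq F^{r+1}=0$, where $F^j$ consists of the classes vanishing on the cells of $Y_a/A$ of dimension $<jd$. Then $F^j/F^{j+1}$ is a subquotient of $\pi_{jd-1}A$. These groups are finite, since $A$ has finite type and its rational homology is even. Choose $e\ge1$ such that $p^e$ kills $\pi_{jd-1}A$ for $1\le j\le r$.

The James splitting gives stable maps $J/J_{c-1}\to S^{cd}$ of degree one on the bottom cell. Using a cellular approximation to the diagonal of $J$, cap product with such a map gives compatible $A$-linear maps $B_k\to\Sigma^{cd}B_{k-c}$. On $\gr_k$ this is multiplication by $\binom{k}{c}$, because $H_*(J)$ is polynomial on a primitive generator. For $a<a'$ we obtain a filtered map $f\colon Y_{a'}\to Y_a$ of degree $\binom{a'+j}{a+j}$ on the $j$-th cell.

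Take $a=p^s-1$ and $a'=p^{s+e}-1$ with $p^s>r$. We apply Kummer's theorem to the sum of $a+j$ and $a'-a=p^{s+e}-p^s$ in base $p$. For $j=0$ there are no carries, so the degree is a $p$-local unit. For $1\le j\le r$ there are $e$ carries, so the degree is divisible by $p^e$.

The first statement shows that $o_{a'}$ is a unit multiple of $f^*o_a$. The second shows that $f^*$ carries $F^jO_a$ into $F^{j+1}O_{a'}$. After $r$ such steps we find that $o_a=0$ for $a=p^{s+re}-1$. These integers are even and arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
Tensoring a James filtration with $\Lambda$ gives a James filtration. By Propositions~\ref{prop:infinity} and \ref{prop:james}, each map $W^*(\cC_{\Lambda\otimes X(m)})\to W^*(\cC_{\Lambda\otimes X(m+1)})$ is injective. Pass to the colimit over $m$.
\end{proof}

\section{Witt groups of the chromatic tower}

We first compute the Witt groups of torsion modules over completed Johnson--Wilson theory. We then show that these receive an isomorphism from each monochromatic layer, and assemble the layers.

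Fix $n\ge1$. Let $E=L_{K(n)}E(n)$, with its $\bE_\infty$-structure \cite{BR} and the trivial involution. It is Landweber exact. Its homotopy ring is graded Noetherian of global dimension $n$, and is concentrated in degrees divisible by $2p-2$. We use the notation
\[\fm=(z_0,\dots,z_{n-1})=(p,v_1,\dots,v_{n-1}),\qquad\kappa=E_*/\fm=\bF_p[v_n^{\pm1}],\]
\[N=p^n-1,\qquad c=\sum_{i=1}^{n-1}(p^i-1).\]
Both $N$ and $c$ are even. Let $\cK\subseteq\Perf(E)$ be the thick subcategory generated by $E/\fm$. The homotopy modules of its objects have finite length.

\subsection{The Whitehead deformation}

\begin{const}
Let $E'$ be obtained from $E$ by inverting some of the $z_i$. Its Whitehead tower $\tau_{\ge2\star}E'$ is a filtered $\bE_\infty$-ring. Write $\cR(E')$ for its perfect modules. As in \cite{Pst} and \cite[\S2]{Bar}, there are symmetric monoidal functors
\[\bar\cR(E')\longleftarrow\cR(E')\longrightarrow\Perf(E')\]
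given by killing and by inverting the deformation parameter $\tau$. We run the tower at double speed because $E'$ is even.

The category $\cR(E')$ is generated by the invertible objects $P_k=\tau_{\ge2\star}\Sigma^{2k}E'$. They satisfy
\[P_a\otimes P_b\simeq P_{a+b},\qquad\map(P_a,P_b)\simeq\tau_{\ge0}\Sigma^{2b-2a}E'.\]
Thus $z_i$ is a map $P_{p^i-1}\to P_0$, the element $v_n$ is an equivalence $P_N\simeq P_0$, and $\tau$ is a map $\Sigma^2P_{-1}\to P_0$. Killing $\tau$ replaces these mapping spectra by their $\pi_0$. Hence
\[\cR(E')\simeq\Perf(\Lambda),\qquad\bar\cR(E')\simeq\Perf(\pi_0\Lambda),\]
where $\Lambda$ is the \emph{connective} ring $\mathrm{End}(P_0\oplus\dots\oplus P_{N-1})$. The second category is the bounded derived category of finitely generated evenly graded $E'_*$-modules. The duality sends $P_k$ to $P_{-k}$, so it preserves projectives.

For $0\le j\le n$, a subscript $j$ denotes the subcategory of objects which vanish when any one of $z_0,\dots,z_{j-1}$ is inverted.
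\end{const}

\begin{lem}\label{lem:supports}
The functor $\cR(E')_j\to\bar\cR(E')_j$ induces an isomorphism on $W^*$. For $j\ge1$ it also induces an equivalence on nonconnective $K$-theory with $p$ inverted.
\end{lem}
\begin{proof}
We argue by induction on $j$, for all $E'$ at once. By the Neeman--Thomason localization theorem, the sequence
\begin{equation}\label{eq:supp}
\cR(E')_{j+1}\longrightarrow\cR(E')_j\longrightarrow\cR(E'[z_j^{-1}])_j
\end{equation}
is exact up to summands, and so is its analogue for $\bar\cR$. The statement about $K$-theory for $j=1$ is Lemma~\ref{lem:K}, and it follows for larger $j$ from \eqref{eq:supp}.

The category $\bar\cR(E')_{j+1}$ has a bounded $t$-structure, so its $K_{-1}$ vanishes \cite{AGH}. Therefore $K_{-1}(\cR(E')_{j+1})[1/p]=0$ as well. By Observation~\ref{obs:loc}, both sequences give long exact sequences of Witt groups. The case $j=0$ is (W3), and the five lemma completes the induction.
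\end{proof}

\begin{prop}\label{prop:E}
The $W(\bZ_{(p)})$-module $W^*(\cK)$ is isomorphic to $W(\bF_p)^{\oplus2}$. The $\bZ[1/p]$-module $K_0(\cK)[1/p]$ is generated by $[E/\fm]$.
\end{prop}
\begin{proof}
Consider the Koszul objects
\[Q_k=P_k\otimes P_0/z_0\otimes\dots\otimes P_0/z_{n-1},\qquad H_k=Q_k\otimes P_0/\tau,\qquad k\in\bZ/N.\]
The $Q_k$ generate $\cR(E)_n$. The $H_k$ generate the kernel $\cT$ of $\cR(E)_n\to\cK$, and the sequence $\cT\to\cR(E)_n\to\cK$ is exact up to summands. Dualizing each cone gives
\[DQ_k\simeq\Sigma^{-n}Q_{-c-k},\qquad DH_k\simeq\Sigma^{-n-3}H_{1-c-k}.\]

The spectrum $\map(P_a,H_k)$ is discrete and equal to $\kappa_{2a-2k}$. This group is $\bF_p$ if $a\equiv k$ modulo $N$, and zero otherwise. The object $H_a$ is built from $P_a$ and from cells $\Sigma^sP_b$ with $s\ge1$. Hence $\map(H_a,H_k)$ is coconnective, and its $\pi_0$ embeds in $\kappa_{2a-2k}$. So Lemma~\ref{lem:simples} applies to $\cT$. The congruence $2k\equiv1-c$ modulo $N$ has no solution, because $N$ and $c$ are even. We conclude that
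\[W^*(\cT)=0,\qquad K_{-1}(\cT)=0.\]
It follows that $K_0(\cR(E)_n)\to K_0(\cK)$ is surjective. Moreover, by Observation~\ref{obs:loc} and Lemma~\ref{lem:supports},
\[W^*(\cK)\cong W^*(\cR(E)_n)\cong W^*(\bar\cR(E)_n).\]

The images of the $Q_k$ in $\bar\cR(E)_n$ are the simple graded modules, so Lemma~\ref{lem:simples} applies to this category too. The congruence $2k\equiv-c$ modulo $N$ has two solutions, which gives the first claim. By Lemma~\ref{lem:supports} again, the $Q_k$ generate $K_0(\cR(E)_n)[1/p]$. Each of them maps to $[\Sigma^{2k}E/\fm]=[E/\fm]$, which gives the second.
\end{proof}

\subsection{Self-dual spectra of type $n$}

Write $I_n=(p,v_1,\dots,v_{n-1})\subset BP_*$.

\begin{lem}\label{lem:moore}
For each $n\ge1$ there are Poincar\'e objects $X_n$ of $\Sp_{\ge n}$ and $X_n'$ of $\Sp_{\ge n}/\Sp_{\ge n+1}$, both of degree $n$, with the following properties.
\begin{enumerate}
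\item $[X_1]=\partial\langle p\rangle$ and $[X_{n+1}]=\partial[X_n']$.
\item The underlying object of $X_n'$ is $\Sigma^\delta X_n$, where $\delta$ is an odd multiple of $p^n-1$.
\item $BP_*X_n$ is cyclic. It has a finite filtration whose quotients are shifts of $BP_*/I_n$, and the number of quotients is a power of $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $X_1$ be the cone of the form $\langle p\rangle$ on $\bS_{(p)}$. Suppose that $(X_n,\varphi)$ has been constructed. By the periodicity theorem (\cite{HS}, \cite[\S4]{HSt}), there is a map $v\colon\Sigma^{2\delta}X_n\to X_n$ which induces multiplication by $v_n^{p^a}$ on $K(n)_*$ for some $a$. Here $\delta=p^a(p^n-1)$.

The form $\varphi$ induces a perfect $K(n)_*$-bilinear pairing on $K(n)_*X_n$. Hence the adjoint $v^\dagger$ also induces $v_n^{p^a}$, and so does the self-adjoint map $u=(v+v^\dagger)/2$. As $\delta$ is even,
\[\varphi u\colon\Sigma^\delta X_n\longrightarrow\Sigma^{-\delta}X_n\simeq\Sigma^nD(\Sigma^\delta X_n)\]
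is a symmetric form of degree $n$. Its cone has type at least $n+1$. We let $X_n'$ be this form and $X_{n+1}$ its cone. Then (1) holds by (W1), and (2) is clear.

On the cyclic module $BP_*X_n$, the map $u$ is multiplication by some element of $BP_*$. It induces a comodule endomorphism of the quotient $BP_*/I_n$, so this element is congruent to $\epsilon v_n^{p^a}$ modulo $I_n$, with $\epsilon\in\bF_p$. We have $\epsilon\ne0$, since otherwise the $E(n)_*$-isomorphism $u$ would be nilpotent on $E(n)_*X_n\neq0$. Thus $u$ is injective on each quotient $BP_*/I_n$ of the filtration, with cokernel filtered by $p^a$ shifts of $BP_*/I_{n+1}$. This proves (3) for $X_{n+1}$.
\end{proof}

\begin{prop}\label{prop:basis}
The classes of $X_n\otimes E$ and $X_n'\otimes E$ form a basis of $W^*(\cK)$ over $W(\bF_p)$. In particular $W^*(\cK)$ is concentrated in degree $n$. Moreover, $[X_n\otimes E]$ generates $K_0(\cK)[1/p]$.
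\end{prop}
\begin{proof}
For $M\in\cK$ and $j\in\bZ/2N$, let $\ell_j(M)$ be the multiplicity of $\Sigma^j\kappa$ as a composition factor of $\pi_*M$. By Lemma~\ref{lem:moore}(3) and Landweber exactness, $\pi_*(X_n\otimes E)$ has length a power of $p$ and lies in degrees of one parity.

The number $\sum_j(-1)^j\ell_j$ is additive on cofibre sequences. It is $1$ on $E/\fm$, and it is a power of $p$ up to sign on $X_n\otimes E$. Together with Proposition~\ref{prop:E}, this proves the last claim.

The universal coefficient spectral sequence collapses to a natural isomorphism
\[\pi_*(\Sigma^nDM)\cong\Ext^n_{E_*}(\pi_*M,E_*).\]
On modules of finite length, the functor on the right is exact and sends $\Sigma^j\kappa$ to $\Sigma^{-2c-j}\kappa$. The involution $j\mapsto-2c-j$ of $\bZ/2N$ has the two fixed points $-c$ and $N-c$.

Suppose that $M$ is Poincar\'e of degree $n$ with lagrangian $U$. Then $\pi_*M$ is an extension of the dual of the image of $\pi_*U$ by that image. So $\ell_{-c}(M)$ and $\ell_{N-c}(M)$ are even. We therefore have a homomorphism
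\[\rho=(\ell_{-c},\ell_{N-c})\colon W^n(\cK)\longrightarrow(\bZ/2)^2,\]
which is invariant under scaling of forms. Extend it by zero to $W^*(\cK)$.

The remaining composition factors of a Poincar\'e object occur in pairs. Since $\pi_*(X_n\otimes E)$ has odd length, $\rho(X_n\otimes E)$ is $(1,0)$ or $(0,1)$. Since $\delta\equiv N$ modulo $2N$, the other vector is $\rho(X_n'\otimes E)$.

The ring $W(\bF_p)$ is local with residue field $\bZ/2$, and $W^*(\cK)$ is free of rank two over it by Proposition~\ref{prop:E}. Hence $\rho$ identifies $W^*(\cK)\otimes_{W(\bF_p)}\bZ/2$ with $(\bZ/2)^2$. The two classes form a basis by Nakayama's lemma.
\end{proof}

\subsection{The \'etale transfer}\label{sec:transfer}

Let $F(n)$ be a finite spectrum of type $n$, and let $S$ be either $L_n^f\bS$ or $L_n\bS$. The thick subcategory of $\Perf(S)$ generated by $S\otimes F(n)$ is equivalent to $\Sp^\omega_{T(n)}$ or $\Sp^\omega_{K(n)}$ respectively.

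\begin{defn}
A \emph{layer of height $n$} is a subcategory $\cC$ of one of these two categories which contains $S\otimes X$ for all $X\in\Sp_{\ge n}$.
\end{defn}

For example, $\Sp_{\ge n}/\Sp_{\ge n+1}$ is a layer, and it maps to every other layer of height $n$. If a map $R\to R'$ of $S$-algebras with involution becomes an equivalence after tensoring with $F(n)$, then $\cC_R\simeq\cC_{R'}$.

Put $R_0=L_{K(n)}MU$ and $R_\infty=L_{K(n)}(MU\otimes E)$, with $C_2$ acting by conjugation on $MU$.

\begin{lem}\label{lem:etale}
For any layer $\cC$ of height $n$, the map $W^*(\cC_{R_0})\to W^*(\cC_{R_\infty})$ is injective.
\end{lem}
\begin{proof}
The rings $\Gamma_0=\pi_*R_0$ and $\Gamma_\infty=\pi_*R_\infty$ are the degreewise $I_n$-adic completions of $v_n^{-1}MU_{(p)*}$ and $MU_*E$. The sequence $p,v_1,\dots,v_{n-1}$ is regular on both.

On both rings the involution is multiplication by $(-1)^j$ in degree $2j$. For $\Gamma_\infty$, this holds because $MU_*E$ embeds in $MU_*\otimes E_*\otimes\bQ$ and $E_*$ lies in degrees divisible by $4$.

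Let $q=p^n$. Consider the formula for the right unit of $BP_*BP$ \cite[A2.2.5]{Rav},
\[{\sum_{i,j}}^F t_i\,\eta_R(v_j)^{p^i}\equiv{\sum_{i,j}}^F v_i\,t_j^{p^i}\pmod p.\]
Reading it in degree $2(p^{n+k}-1)$ for each $k\ge1$ gives
\[\Gamma_\infty/I_n=(\Gamma_0/I_n)[t_1,t_2,\dots]/(f_1,f_2,\dots),\qquad f_k=t_k^{q}-v_n^{p^k-1}t_k+g_k(t_1,\dots,t_{k-1}).\]
Here $|t_k|=2p^k-2$, and $f_k$ is homogeneous.

Define inductively $\Gamma_k=\Gamma_{k-1}[t_k]/(\tilde f_k)$, where $\tilde f_k$ is a monic homogeneous lift of $f_k$ of degree $q$ in $t_k$. The derivative of $\tilde f_k$ is a unit modulo $I_n$, hence a unit. So $\Gamma_k$ is finite free and \'etale over $\Gamma_{k-1}$ in the graded sense. Hensel's lemma provides compatible maps $\Gamma_k\to\Gamma_\infty$, and $\colim_k\Gamma_k\to\Gamma_\infty$ is an isomorphism modulo $I_n$. All these maps are equivariant when $C_2$ acts by $(-1)^j$ in degree $2j$.

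We now use graded \'etale rigidity (\cite[Theorem 4.33]{HP}; see \cite{Li} for the relative form). It says that for a map $R\to R'$ of $\bE_\infty$-rings, $\pi_*$ is an equivalence from the $\infty$-category of $\bE_\infty$-$R$-algebras over $R'$ with \'etale homotopy rings to the category of graded \'etale $\pi_*R$-algebras over $\pi_*R'$. Our algebraic tower is therefore realized by a $C_2$-equivariant tower
\[R_0\to R_1\to R_2\to\cdots\to R_\infty.\]
The map $\colim_kR_k\to R_\infty$ is an equivalence modulo $I_n$, and hence after tensoring with $F(n)$. Thus $\cC_{R_\infty}=\colim_k\cC_{R_k}$, and it is enough to show that each map $W^*(\cC_{R_{k-1}})\to W^*(\cC_{R_k})$ is injective.

We have $(q-1)|t_k|=(p^k-1)|v_n|$. So there is an $R_{k-1}$-linear map $s\colon R_k\to R_{k-1}$ with
\[s(t_k^j)=0\quad(0\le j<q-1),\qquad s(t_k^{q-1})=v_n^{p^k-1}.\]
It commutes with the involution on homotopy groups. As $R_k$ is free over $R_{k-1}$ and $2$ is invertible, it refines to an equivariant map.

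The pairing $s(xy)$ is perfect, since its matrix is triangular about the antidiagonal with units on the antidiagonal. Hence $s$ makes restriction of scalars a duality preserving functor $\cC_{R_k}\to\cC_{R_{k-1}}$. Its composite with base change is the tensor product with the Poincar\'e object $(R_k,s)$.

The free submodule on the $t_k^j$ with $j<(q-1)/2$ is isotropic. Surgery on it leaves a form on the free module of rank one generated by $t_k^{(q-1)/2}$. Tensoring with this invertible form is an equivalence of categories with duality. So the composite induces an automorphism of $W^*(\cC_{R_{k-1}})$, and base change is injective.
\end{proof}

\begin{thm}\label{thm:layer}
For every layer $\cC$ of height $n$, base change gives an isomorphism $W^*(\cC)\cong W^*(\cK)$. Thus $W^*(\cC)$ is concentrated in degree $n$, and is free over $W(\bF_p)$ on $[X_n]$ and $[X_n']$.
\end{thm}
\begin{proof}
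Surjectivity follows from Proposition~\ref{prop:basis}. The same proposition shows that the dense subcategory $\cC_E\subseteq\cK$ satisfies the hypothesis of (W2). It remains to prove that $W^*(\cC)\to W^*(\cC_E)$ is injective.

The telescope conjecture holds for $MU$, that is, $L_n^fMU\simeq L_nMU$ \cite{Hov}. So $S\otimes MU\to R_0$ is an equivalence after tensoring with $F(n)$, and $\cC_{MU}\simeq\cC_{R_0}$. By Theorem~\ref{E} and Lemma~\ref{lem:etale}, the composite
\[W^*(\cC)\longrightarrow W^*(\cC_{R_0})\longrightarrow W^*(\cC_{R_\infty})\]
is injective. It factors through $W^*(\cC_E)$, by means of the equivariant map $E\to R_\infty$.
\end{proof}

\subsection{Assembling the layers}

\begin{proof}[Proof of Theorem~\ref{A} and Corollary~\ref{D}]
We show by induction that $W^*(\Sp_{\ge n})$ is free over $W(\bF_p)$ on $[X_n]$.

By (W3) we have $W^*(\Sp_{\ge0})=W(\bZ_{(p)})$, concentrated in degree $0$. Also $\Sp_{\ge0}/\Sp_{\ge1}=\Perf(\bQ)$. The map $W(\bZ_{(p)})\to W(\bQ)$ is injective, and its cokernel is $W(\bF_p)$, generated by $\langle p\rangle$. Now (W1) gives the case $n=1$.

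Assume the claim for $n$. By Theorem~\ref{thm:layer}, the map
\[W^*(\Sp_{\ge n})\longrightarrow W^*(\Sp_{\ge n}/\Sp_{\ge n+1})=W(\bF_p)[X_n]\oplus W(\bF_p)[X_n']\]
is the inclusion of the first summand. By (W1), the boundary map identifies the second summand with $W^*(\Sp_{\ge n+1})$. It sends $[X_n']$ to $[X_{n+1}]$. This proves Theorem~\ref{A}.

We have also obtained short exact sequences
\[0\to W^n(\Sp_{\ge n})\to W^n(\Sp_{\ge n}/\Sp_{\ge n+1})\to W^{n+1}(\Sp_{\ge n+1})\to0.\]
For $n\ge1$ the middle term is $W^n(\Sp^\omega_{K(n)})$, by Theorem~\ref{thm:layer}. Splicing these sequences gives Corollary~\ref{D}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The statements about $\Sp^\omega_{T(n)}$ and $\Sp^\omega_{K(n)}$ are instances of Theorem~\ref{thm:layer}.

Let $S$ be $L_n^f\bS$ or $L_n\bS$. For $0\le j\le n+1$, let $\cP_j\subseteq\Perf(S)$ be the thick subcategory generated by $S\otimes F(j)$. Thus $\cP_0=\Perf(S)$ and $\cP_{n+1}=0$. For $j\le n$ the quotient $\cP_j/\cP_{j+1}$ embeds fully faithfully in $\Perf(L_j^fS)$. The ring $L_j^fS$ is $L_j^f\bS$ in the first case, and $L_j\bS$ in the second \cite[\S6]{HSt}. So this quotient is $\Perf(\bQ)$ for $j=0$, and a layer of height $j$ for $1\le j\le n$.

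By Theorem~\ref{thm:layer}, each functor $\Sp_{\ge j}/\Sp_{\ge j+1}\to\cP_j/\cP_{j+1}$ is an isomorphism on $W^*$. Induction on $j$, using (W1) and the five lemma, gives
\[W^*(\Sp_{\ge0}/\Sp_{\ge n+1})\cong W^*(S)\]
for both choices of $S$. In particular $\LL(L_n^f\bS)\simeq\LL(L_n\bS)$.

The map $W^*(\Sp_{\ge n+1})\to W^*(\Sp_{\ge0})$ factors through $W^*(\Sp_{\ge n})$. It therefore vanishes for degree reasons, by Theorem~\ref{A}. So (W1) gives short exact sequences
\[0\to W^i(\bZ_{(p)})\to W^i(L_n\bS)\xrightarrow{\partial}W^{i+1}(\Sp_{\ge n+1})\to0.\]
The summand $W(\bF_p)[X_n']$ of $W^n(\Sp_{\ge n}/\Sp_{\ge n+1})$ maps to $W^n(L_n\bS)$, and then isomorphically onto $W^{n+1}(\Sp_{\ge n+1})$. This splits the sequence. The summand is represented by spectra of type at least $n$, so it maps to zero in $W^n(L_{n-1}\bS)$.
\end{proof}

\appendix
\section{Torsion modules over connective rings}

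We record the consequence of Waldhausen's connectivity argument \cite{Wal78} which was used in Lemma~\ref{lem:supports}. Write $\Perf(\Lambda)_p$ for the perfect modules which vanish after inverting $p$.

\begin{lem}\label{lem:K}
For a connective ring spectrum $\Lambda$, the map
\[K(\Perf(\Lambda)_p)[1/p]\longrightarrow K(\Perf(\pi_0\Lambda)_p)[1/p]\]
of nonconnective $K$-theory spectra is an equivalence.
\end{lem}
\begin{proof}
Let $\Lambda'=\pi_0\Lambda\times_{\pi_0\Lambda[1/p]}\Lambda[1/p]$. This ring is connective. The map $\Lambda'\to\pi_0\Lambda$ is an equivalence modulo $p$, so $\Perf(\Lambda')_p\simeq\Perf(\pi_0\Lambda)_p$.

The map $\Lambda\to\Lambda'$ is an isomorphism on $\pi_0$ and an equivalence after inverting $p$. By the localization sequence, it suffices to show that $K(\Lambda)[1/p]\simeq K(\Lambda')[1/p]$.

In degrees $\le0$, the $K$-groups of a connective ring depend only on $\pi_0$. The fibre of $BGL(\Lambda)\to BGL(\Lambda')$ is connected, and its homotopy groups are abelian $p$-power torsion groups. It is therefore acyclic for $\bZ[1/p]$-homology. So the map of plus constructions is a $\bZ[1/p]$-homology equivalence of infinite loop spaces, which proves the claim in positive degrees.
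\end{proof}

\end{document}
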